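\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Bounded Ricci curvature and Hausdorff dimension]{Two-sided Ricci bounds and non-integer Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

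\begin{document}

\begin{abstract}
We join different Kasner metrics by almost Ricci-flat walls of Schwarzschild bubbles, and deduce that a collapsed limit of manifolds with two-sided bounded Ricci curvature can have non-integer Hausdorff dimension, larger than the dimension of its regular set.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A Ricci limit space is a pointed Gromov--Hausdorff limit $Y$ of complete Riemannian $n$-manifolds with a uniform lower bound on the Ricci curvature. By Cheeger--Colding \cite{cc97,cc00} and Colding--Naber \cite{con12}, there is a unique integer $k\le n$, the \textit{rectifiable dimension}, such that the tangent cone is $\R^k$ at almost every point for the limit measure. A point is \textit{regular} if it has a unique tangent cone and this cone is Euclidean, and \textit{singular} otherwise. If the sequence does not collapse, then both $k$ and the Hausdorff dimension of $Y$ are equal to $n$.

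Cheeger and Colding asked whether the Hausdorff dimension is still an integer when the sequence collapses, and whether the singular set can have larger Hausdorff dimension than the regular set. Both questions were answered by Pan--Wei \cite{pw22}, who found limits whose singular set is a snowflaked line of arbitrarily large dimension. These limits are Grushin half-planes \cite{dhpw23}. The construction relies on a round sphere which shrinks to a point, so the Ricci curvature is unbounded above along the sequence.

Under a two-sided bound $|\Ric|\le C$, limits are known to be much more regular in several situations. Non-collapsed limits are manifolds outside a closed set of codimension four \cite{and90,chn15}. For collapsing sequences there are $\e$-regularity theorems in dimension four \cite{ct06} and under topological assumptions \cite{nz16}, and the limits of hyperk\"ahler K3 surfaces have been described \cite{sz24}. With a bound on the sectional curvature, the Hausdorff dimension is always an integer \cite{fuk88,bgp92}. To our knowledge, the two questions of Cheeger and Colding have remained open for two-sided Ricci bounds. We answer them here, even for Ricci curvature tending uniformly to zero:

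\begin{theorem}\label{main}
Let $3<d<2+2/\sqrt3$. There is an integer $n$ and a sequence of complete pointed Riemannian $n$-manifolds $(M_i,g_i,o_i)$ with $|\Ric(g_i)|\le 1/i$ which converges to a space $Y$ with the following properties.
\begin{itemize}
\item[\textup{(1)}] $Y$ is homeomorphic to the half-space $[0,\infty)\times\R^2$.
\item[\textup{(2)}] The regular set of $Y$ is its interior, which is a smooth Riemannian $3$-manifold.
\item[\textup{(3)}] The singular set has Hausdorff dimension $d$, and hence so does $Y$.
\end{itemize}
If $d<3+2/503$, one can take $n=28$.
\end{theorem}

There are also compact examples, and examples of every large dimension:

\begin{theorem}\label{variants}\leavevmode
\begin{itemize}
\item[\textup{(1)}] For $d$ and $n$ as above, there is a sequence of closed $n$-manifolds with uniformly bounded diameter and $|\Ric|$ whose limit has rectifiable dimension $3$ and Hausdorff dimension $d$.
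\item[\textup{(2)}] Every real number greater than $21$ is the Hausdorff dimension of a limit of complete manifolds of fixed dimension with $\sup|\Ric|\to0$. Among such limits, the difference between the Hausdorff and rectifiable dimensions is unbounded.
\end{itemize}
\end{theorem}

We have not tried to optimize the numerical constants. Our metrics are not Einstein, and we do not know whether the same limits arise from exactly Ricci-flat manifolds.

\subsection{Walls between Kasner metrics}\label{introwalls}

The space $Y$ is a \textit{Grushin half-space} $Y_{a,b}$, i.e.\ the completion of $(0,\infty)\times\R^2$ with the metric
\begin{equation}\label{grushin}
d\rho^2+\rho^{-2a}dy_1^2+\rho^{-2b}dy_2^2,\qquad(a,b>0).
\end{equation}
Its boundary has Hausdorff dimension $2+a+b$, so we need $a+b>1$.

Away from the boundary, \eqref{grushin} is a limit of explicit Ricci-flat metrics. Call a real symmetric matrix $K$ a \textit{Kasner matrix} if $H\coloneqq\tr K>0$ and $\tr(K^2)=H^2$. The associated \textit{Kasner metric}
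$$g_K\coloneqq d\xi^2+\big\langle(1+H\xi)^{2K/H}\,\cdot\,,\,\cdot\,\big\rangle,\qquad(\xi>-1/H)$$
is Ricci-flat, and the eigenvalues of $K/H$ are called its \textit{exponents}. If two exponents are $-a$ and $-b$, then collapsing all the other directions gives \eqref{grushin}.

The difficulty is to fill in the singularity at $\xi=-1/H$ without closing up these two directions. The periodic Schwarzschild solution of Myers \cite{mye87} and Korotkin--Nicolai \cite{kn94} does this when there is only one negative exponent. We produce a second one by inserting a wall across which the Kasner matrix jumps.

Fix $N\ge1$ and write the coordinates of $\R^{N+4}$ as $(w_1,w_2,t_0,t_1,\ldots,t_{N+1})$. Let $\Pi_w$ and $\Pi_t$ be the orthogonal projections onto the $(w_1,w_2)$-plane and the $(t_1,\ldots,t_N)$-space. We write $K_{ll}$ for the diagonal entry of a matrix $K$ at $t_l$. Let $K^-$ be a Kasner matrix of trace $1$ such that $K^-\Pi_t=0$, the $t_{N+1}$-axis is an eigendirection, and
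\begin{equation}\label{sigma}
\sigma\coloneqq-K^-_{00}-K^-_{N+1,N+1}\in(0,\tfrac12).
\end{equation}
Define
\begin{equation}\label{jump}
K^+\coloneqq K^--\kappa\,\Pi_w+\frac{\kappa}{N}\,\Pi_t,\qquad\kappa\coloneqq\frac{2N\sigma}{N+1}.
\end{equation}
Then $\tr K^+=1-\kappa>0$. Since $\tr(K^-\Pi_w)=1+\sigma$, we also have
$$\tr\big((K^+)^2\big)=1-2\kappa(1+\sigma)+2\kappa^2+\kappa^2/N=(1-\kappa)^2,$$
so $K^+$ is a Kasner matrix. Our main technical result is that $g_{K^-}$ can be joined to $g_{K^+}$ with arbitrarily small Ricci curvature:

\begin{proposition}\label{wall}
There are constants $C_0$ and $-\frac12<\xi_-<0<\xi_+$, depending only on $N$ and $K^-$, with the following property. Let $\Lambda\subseteq\R^2$ be a lattice and let $\eta>0$. For all sufficiently small $\delta>0$, there is a Riemannian $(N+5)$-manifold $W=W_-\cup W_0\cup W_+$ such that:
\begin{itemize}
\item[\textup{(1)}] $|\Ric|\le\eta$.
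\item[\textup{(2)}] $W_-$ is the region $\xi\le\xi_-$ of $g_{K^-}$ and $W_+$ is the region $\xi\ge\xi_+$ of $g_{K^+}$, where $t_1,\ldots,t_N$ are periodic with a common period at most $1$. They are attached to the two boundary components of $W_0$.
\item[\textup{(3)}] The translations of $w$ by $\delta\Lambda$ and of $(t_0,t_{N+1})$ by $\R^2$ extend to an isometric action on $W$, cocompact on $W_0$. The functions $w_1,w_2,t_0,t_{N+1}$ extend equivariantly to $W$, with gradients bounded by $C_0$ on $W_0$.
\item[\textup{(4)}] Every point of $W_0$ is within distance $C_0$ of $W_+$.
\end{itemize}
\end{proposition}

The wall is a doubly periodic array of small Riemannian Schwarzschild metrics of $N$ different types, where a bubble of type $j$ closes off the circle $t_j$. Inserting Schwarzschild metrics into a collapsed circle factor is an idea of Anderson \cite{and92}. A wall of Taub--NUT bubbles, governed by the same Green function as ours, appears in the work of Hein--Sun--Viaclovsky--Zhang \cite{hsvz22}. For $N=1$, the rule \eqref{jump} is formally the Kasner transition of Belinskii--Khalatnikov--Lifshitz \cite{bkl70}. We will need $N$ large to reach $a+b>1$, and we will need the $w$-plane to be tilted with respect to the eigenspaces of $K^-$.

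\subsection{Organization of the paper}

The wall (Proposition \ref{wall}) is built in \S\ref{secwall}. In \S\ref{seclimit} we attach it to the periodic Schwarzschild solution, identify the limit, and obtain Theorems \ref{main} and \ref{variants}.

\section{Walls of Schwarzschild bubbles}\label{secwall}

This section contains the proof of Proposition \ref{wall}. We multiply all lengths and coordinates by $1/\delta$. The array is then $\Lambda$-periodic, the bubbles have size comparable to $\delta$, and we must achieve $|\Ric|\le\eta\delta^2$. We therefore solve the Einstein equation to second order in $\delta$, by explicit formulas near the bubbles and by a convolution elsewhere.

Constants $C,c>0$ are independent of $\delta$ but may depend on $N$, $K^-$ and $\Lambda$. We say that a function \textit{decays} if it and all its derivatives tend to zero exponentially as $|x|\to\infty$, where $x$ is the coordinate normal to the wall.

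\subsection{Kaluza--Klein metrics}

Let $X=(x,w_1,w_2)$ be the coordinates on $\R^3$ and $g_0$ the Euclidean metric. A \textit{field} on an open subset of $\R^3$ is a triple $\Phi=(\gamma,A,U)$, where $\gamma$ is a symmetric $2$-tensor, $A$ is a $1$-form, and $U=(U_0,\ldots,U_{N+1})$ is a tuple of functions. Let $S\coloneqq\sum_lU_l$. When $g_0+\gamma>0$, put
$$G(\Phi)\coloneqq e^{-2S}(g_0+\gamma)+e^{2U_0}(dt_0+A)^2+\sum_{l=1}^{N+1}e^{2U_l}dt_l^2.$$
Call a symmetric $2$-tensor \textit{admissible} if it is invariant under translations of all the $t_l$ and under the reflections $t_l\mapsto-t_l$ for $l\ge1$. The admissible metrics are exactly the $G(\Phi)$, and their Ricci tensors are admissible. The derivative $G'(0)$ is a pointwise linear isomorphism from fields to admissible tensors.

In coordinates,
\begin{equation}\label{quasilinear}
\Ric(G(\Phi))=\mathsf P(\Phi)\,\p^2\Phi+\mathsf Q(\Phi)(\p\Phi,\p\Phi)
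\end{equation}
with smooth coefficients $\mathsf P$ and $\mathsf Q$. If $k=G'(0)\Phi$ and $\cB k\coloneqq\dv k-\frac12d\tr k$, the linearization at the flat metric is
\begin{equation}\label{linear}
L\Phi\coloneqq\mathsf P(0)\,\p^2\Phi=-\tfrac12\Delta k+\Sym\nabla\cB k.
\end{equation}
It vanishes on affine fields, and on \textit{pure gauge} fields $(\mathcal L_Zg_0,d\varphi,0)$, where $Z$ is a vector field and $\varphi$ a function. It also vanishes on $(0,0,U)$ when $U$ is harmonic, since then $k=2\sum_lU_l(dt_l^2-g_0)$ and $\cB k=0$.

A \textit{rotation form} about a point is the $1$-form dual to an infinitesimal rotation about that point.

\begin{lemma}\label{gauge}
Suppose that $\gamma$ and $A$ are affine on a ball. After adding a pure gauge field supported in the ball, we can assume that, on the concentric ball of half the radius, $\gamma=0$ and $A$ is a rotation form about the centre.
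\end{lemma}

\begin{proof}
An affine symmetric tensor equals $\mathcal L_Zg_0$ for a polynomial vector field $Z$ of degree at most two. An affine $1$-form is a rotation form plus an exact form $d\varphi$. Cut off $Z$ and $\varphi$.
\end{proof}

Near a bubble of type $j\in\{1,\ldots,N\}$, we group the circle $t_j$ with the base. Let
$$\Sigma\coloneqq\sum_{l\ne j}U_l,\qquad V\coloneqq\tfrac12(S+U_j),\qquad\bar g\coloneqq e^{-2V}(g_0+\gamma)+e^{2V}dt_j^2.$$
Then
\begin{equation}\label{fourd}
G(\Phi)=e^{-\Sigma}\bar g+e^{2U_0}(dt_0+A)^2+\sum_{l\ne0,j}e^{2U_l}dt_l^2.
\end{equation}
The right-hand side makes sense for any Riemannian $4$-manifold with metric $\bar g$, a $1$-form $A$, and functions $U_l$ for $l\ne j$. For a $2$-form $F$ on a $4$-manifold, write $|F|^2=F_{pq}F^{pq}$ and
$$T(F)_{pq}\coloneqq\tfrac12\big(F_{pr}F_q{}^r-\tfrac14|F|^2\bar g_{pq}\big).$$

\begin{lemma}\label{reduction}
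Let $F=dA$ and $\Psi=2U_0+\Sigma$, and define, with respect to $\bar g$,
\begin{align*}
\cG&\coloneqq\Ric(\bar g)-\sum_{l\ne j}dU_l^2-\tfrac12d\Sigma^2-e^\Psi T(F),&\cM&\coloneqq d^*F-\iota_{\nabla\Psi}F,\\
\cE_0&\coloneqq\Delta U_0-\tfrac14e^\Psi|F|^2,&\cE_l&\coloneqq\Delta U_l\quad(l\ne0,j).
\end{align*}
Where all $|U_l|\le1$, the norm of the Ricci tensor of \eqref{fourd} is comparable to $|\cG|+|\cM|+\sum_l|\cE_l|$, with constants depending only on $N$.
\end{lemma}

\begin{proof}
Let $e_l$ be the unit vector along $\p/\p t_l$. The formulas for Riemannian submersions and conformal changes \cite[Chapter 9 and \S1.J]{bes87} give $\Ric(e_l,e_l)=-e^\Sigma\cE_l$. On horizontal vectors, they give $\Ric(e_0,\cdot)=\frac12e^{U_0+\Sigma}\cM$ and $\Ric=\cG+\frac12(\sum_l\cE_l)\bar g$. All other components vanish.
\end{proof}

\subsection{The Riemannian Schwarzschild metric}

For $\mu>0$, let $B_\mu\cong\R^2\times S^2$ carry the complete Ricci-flat metric
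$$g_\mu=f\,dt^2+f^{-1}dr^2+r^2g_{S^2},\qquad f=1-\frac{2\mu}r,\qquad(r\ge2\mu,\ t\in\R/8\pi\mu\Z).$$
The function $r$ and the $1$-form $f\,dt$ are smooth on $B_\mu$. Put $s\coloneqq r-\mu\ge\mu$. Using $s$ and the $S^2$-factor as polar coordinates defines a smooth $1$-Lipschitz map $X:B_\mu\to\R^3$, by which we pull back functions and tensors without comment. For $s>\mu$,
\begin{equation}\label{schw}
g_\mu=e^{2V}dt^2+e^{-2V}\big(ds^2+(s^2-\mu^2)g_{S^2}\big),\qquad e^{2V}=\frac{s-\mu}{s+\mu}.
\end{equation}
Thus, to first order in $\mu$, we have $V=-\mu/s$ and $\gamma=0$. On $t$-invariant functions,
\begin{equation}\label{laplace}
r^2\Delta_{g_\mu}=\p_s(s^2-\mu^2)\p_s+\Delta_{S^2}=s^2\Delta_{g_0}-\mu^2\p_s^2.
\end{equation}
In particular, linear functions of $X$ are harmonic on $B_\mu$. Fix $s_0>0$.

\begin{definition}
A family of smooth tensors $\tau$ on $\{s\le s_0\}\subseteq B_\mu$, for small $\mu$, has \textit{order $k$} if:
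\begin{itemize}
\item[(i)] $|\nabla^i\tau|\le Cs^{k-i}$ for $i=0,1,2$, uniformly in $\mu$;
\item[(ii)] $\tau$ is invariant under translations and reflections of $t$;
\item[(iii)] for $X\ne0$, its components in the coordinates $(X,t)$ are smooth in $(\mu,X)$ up to $\mu=0$.
\end{itemize}
\end{definition}

By scaling, the pullback of a smooth tensor vanishing to order $k$ at $X=0$ has order $k$. Likewise $r$ has order $1$, and $f\,dt$ and functions on $S^2$ have order $0$. An infinitesimal rotation $R$ of $\R^3$ is a Killing field on $B_\mu$, and its $g_\mu$-dual $R^\flat$ has order $1$.

Let $\Ric'$ be the linearization of the Ricci tensor at $g_\mu$. For a function $u$ of $X$, let $u^{(k)}$ be the term of degree $k$ in its Taylor series at $0$. We first extend harmonic fields across the bubble. The leading term in (2) below is the static quadrupole perturbation of Regge--Wheeler \cite{rw57}.

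\begin{lemma}\label{firstorder}
Let $u$ and $v$ be harmonic near the closed ball $|X|\le s_0$ in $\R^3$, with $v(0)=0$ and $v(-X)=v(X)$.
\begin{itemize}
\item[\textup{(1)}] The function $\hat u\coloneqq u-\mu^2s^{-2}\big(\frac13u^{(2)}+\frac35u^{(3)}\big)$ satisfies $|\Delta_{g_\mu}\hat u|\le C\mu^2$, and $\hat u-u^{(0)}-u^{(1)}$ has order $2$.
\item[\textup{(2)}] There is a symmetric tensor $h$ of order $2$ with $|\Ric'h|\le C\mu s$ which equals $2v(dt^2-g_0)$ at $\mu=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By \eqref{laplace}, the terms of degree at most three give harmonic functions on $B_\mu$, since $s^2-\frac13\mu^2$ and $s^3-\frac35\mu^2s$ are multiples of Legendre polynomials in $s/\mu$. The remainder $\tilde u$ vanishes to fourth order, so $\Delta_{g_\mu}\tilde u=-\mu^2r^{-2}\p_s^2\tilde u=O(\mu^2)$.

(2) Write $v^{(2)}=s^2\mathsf Y$, so that $\Delta_{S^2}\mathsf Y=-6\mathsf Y$. Let $h=h'+h''$, where
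$$h'=2\mathsf Y\big(r^2f^2dt^2-r^2dr^2-r^2(r^2-2\mu^2)g_{S^2}\big),\qquad h''=2(v-v^{(2)})(f^2dt^2-g_0).$$
We claim that $\Ric'h'=0$. A metric $e^{2V}dt^2+e^{-2V}\tilde\gamma$ is Ricci-flat if and only if $\Delta_{\tilde\gamma}V=0$ and $\Ric(\tilde\gamma)=2dV^2$. For $\tilde\gamma=ds^2+e^{2\psi}g_{S^2}$, the radial, mixed and spherical components of $\Ric(\tilde\gamma)$ are
$$-2(\psi_{ss}+\psi_s^2),\qquad-d_{S^2}\psi_s,\qquad\big(1-\Delta_{S^2}\psi-\tfrac12(e^{2\psi})_{ss}\big)g_{S^2}.$$
In \eqref{schw} we have $e^{2\psi}=s^2-\mu^2$ and $V_s=\mu e^{-2\psi}$, and $h'$ is the variation
$$\dot V=(s^2-\mu^2)\mathsf Y,\qquad\dot\psi=-2\mu s\mathsf Y.$$
The three components vary by $8\mu se^{-2\psi}\mathsf Y$, $2\mu\,d\mathsf Y$ and $0$, and so do those of $2dV^2$. The variation of $\Delta_{\tilde\gamma}V$ is $\Delta_{\tilde\gamma}\dot V+2\dot\psi_sV_s=(4\mu^2-4\mu^2)e^{-2\psi}\mathsf Y=0$. This proves the claim.

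Since $v$ is even, $h''$ has order $4$. Hence $|\Ric'h''|\le Cs^2\le C\mu s$ for $s\le2\mu$. For $s\ge2\mu$, the metric $g_\mu$ is flat up to a relative error $O(\mu/s)$, with scale-invariant bounds on derivatives. Up to the same relative error, $h''$ is $2(v-v^{(2)})(dt^2-g_0)$, which solves the flat linearized equation. So $|\Ric'h''|\le C\mu s$ there too.
\end{proof}

Next, we solve for the quadratic terms created by linear fields. Recall that $d^*dR^\flat=0$ for a Killing field $R$ on a Ricci-flat manifold, as in Wald's solution \cite{wal74}, and that $\frac12\Delta|R|^2=\frac14|dR^\flat|^2$.

\begin{lemma}\label{secondorder}
Let $\ell$ be a linear function of $X$ and $R$ an infinitesimal rotation. Each of the equations
$$\Ric'q_1=d\ell^2,\qquad\Ric'q_2=T(dR^\flat),\qquad d^*d\alpha=\iota_{\nabla\ell}dR^\flat$$
on $B_\mu$ has a solution of order $2$.
\end{lemma}

\begin{proof}
Let $(\theta,\phi)$ be spherical coordinates. For the first equation, we may assume that $\ell=s\cos\theta$. Let $\varrho=|\p_t||\p_\phi|=\sqrt{s^2-\mu^2}\sin\theta$. The metric $g_2\coloneqq f^{-1}dr^2+r^2d\theta^2$ is conformal to $d\varrho^2+d\ell^2$. Replacing $g_2$ by $e^{2\nu}g_2$ in $g_\mu$, for a function $\nu(r,\theta)$, changes the Ricci tensor by
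$$d\nu\otimes d\log\varrho+d\log\varrho\otimes d\nu-\big(\Delta_{g_2}\nu+\langle d\nu,d\log\varrho\rangle\big)g_2.$$
For $\nu=-\varrho^2/4$, this is $d\ell^2$. So we can take
$$q_1=-\tfrac12\varrho^2g_2=-\tfrac12\big(|\p_t|^2|\p_\phi|^2g_\mu-|\p_\phi|^2(\p_t^\flat)^2-|\p_t|^2(\p_\phi^\flat)^2\big).$$
The last expression shows that $q_1$ is smooth and has order $2$.

For the second equation, we use the Kaluza--Klein twist of \cite{dggh94}. Pull back the Ricci-flat metric $g_\mu+dt_0^2$ by the map which flows along $R$ for time $\e t_0$. The result has the form \eqref{fourd}, with only $U_0$ present and
$$e^{2U_0}=1+\e^2|R|^2,\qquad A=\e e^{-2U_0}R^\flat,\qquad\bar g=e^{U_0}\big(g_\mu-\e^2e^{-2U_0}(R^\flat)^2\big).$$
The coefficient of $\e^2$ in the equation $\cG=0$ shows that $q_2=\frac12|R|^2g_\mu-(R^\flat)^2$ is a solution.

For the third, the Weitzenb\"ock formula and $\Delta\ell=0$ give
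$$d^*d(\ell R^\flat)=-\iota_{\nabla\ell}dR^\flat+d(R\ell).$$
A direct computation gives $d^*d(\frac12r^2\cos\theta\,dr)=d(s\cos\theta)$. Since $R\ell$ is again linear, $\alpha=\frac12r^2s^{-1}(R\ell)\,dr-\ell R^\flat$ is a solution.
\end{proof}

\subsection{The linearized wall}

The metrics $g_{K^\pm}$ are admissible. In each of them, replace $\xi$ by the coordinate $x$ with $dx=e^Sd\xi$ and $x(0)=0$. Then $g_{K^\pm}=G(\Phi^\pm(x))$, where $\Phi^\pm(0)=0$ and $\gamma$ has no $dx$ component. Fix $x_0>0$ so small that, for both metrics, $|x|\le x_0$ lies in the region $|\xi|<\frac12$. Let $\xi_\pm$ be the value of $\xi$ at $x=\pm x_0$ for $g_{K^\pm}$. In our rescaled coordinates, the two Kasner metrics are $G(\Phi^\pm(\delta x))$.

The derivative $\dot\Phi^\pm$ at $x=0$ is given by
$$\dot U_l=K^\pm_{ll},\qquad\dot A=2K^\pm(\p_{t_0},\cdot)|_w,\qquad\dot\gamma=2\big(K^\pm+\dot S\,\mathrm{Id}\big)|_w,$$
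where $|_w$ denotes restriction to the $w$-plane. By \eqref{jump}, $\dot A$ and $\dot\gamma$ are the same on both sides. The only jump is in $\dot U_1,\ldots,\dot U_N$, each of which goes from $0$ to $\kappa/N$.

Let $|\Lambda|$ be the area of $\R^2/\Lambda$. Let $\Gamma$ be a Green function on $\R\times\R^2/\Lambda$ which is even in $x$ and in $w$, such that $\Gamma+1/|X|$ is smooth near $0$ and $\Gamma-2\pi|x|/|\Lambda|$ is a constant plus a decaying function. It is obtained by Fourier expansion in $w$, and is unique up to an additive constant. Choose a primitive vector $\lambda\in\Lambda$ and put
$$X_j\coloneqq(0,j\lambda/N),\qquad\Gamma_j\coloneqq\Gamma(\,\cdot-X_j),\qquad m\coloneqq\frac{\kappa|\Lambda|}{4\pi N},\qquad(1\le j\le N).$$
On $\Omega\coloneqq(\R\times\R^2/\Lambda)\setminus\{X_1,\ldots,X_N\}$, define
$$\Phi_1\coloneqq\tfrac12(\dot\Phi^++\dot\Phi^-)\,x+\big(0,0,(0,m\Gamma_1,\ldots,m\Gamma_N,0)\big).$$
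Then $L\Phi_1=0$ on $\Omega$. As $x\to\pm\infty$, the field $\Phi_1-x\dot\Phi^\pm$ is a constant plus a decaying field.

The function $V=\frac12(S+U_j)$ of $\Phi_1$ is
$$\frac12\Big(-\sigma+\frac\kappa2+\frac\kappa{2N}\Big)x+\frac m2\Big(\Gamma_j+\sum_{i=1}^N\Gamma_i\Big).$$
The coefficient of $x$ vanishes by the choice of $\kappa$; this says that no force acts on the bubbles. Since the $X_i$ form a subgroup, we conclude that near $X_j$,
\begin{equation}\label{balance}
V=-\frac ms+v,\qquad s=|X-X_j|,
\end{equation}
where $v$ is harmonic and even about $X_j$. The value $v(X_j)$ does not depend on $j$, and we choose the constant in $\Gamma$ to make it zero.

Let $D$ be the dihedral group generated by the following two maps, where the indices $1\le j\le N$ are taken modulo $N$:
\begin{itemize}
\item the translation $w\mapsto w+\lambda/N$, combined with the permutation $j\mapsto j+1$ of the circles;
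\item the involution $(w,t_0)\mapsto(-w,-t_0)$, combined with $j\mapsto-j$.
\end{itemize}
It preserves both Kasner metrics and $\Phi_1$. Fix $s_0<\frac12$ such that the balls of radius $2s_0$ about the $X_j$ are embedded and disjoint. Using Lemma \ref{gauge} and averaging over $D$, we modify $\Phi_1$ so that, on each ball $s\le s_0$, we have $\gamma=0$ and $A$ is a rotation form. The properties of $\Phi_1$ stated above are unaffected.

Let $\zeta$ be a smooth function equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. Let $\chi$ be a smooth function supported in $(-x_0,x_0)$ and equal to $1$ near $0$. For $|x|\le x_0/\delta$, with $\pm$ the sign of $x$, define
$$\Phi^{\mathrm{out}}_\delta\coloneqq\zeta(x)\Phi^\pm(\delta x)+\delta\chi(\delta x)\big(\Phi_1-\zeta(x)\,x\dot\Phi^\pm\big).$$
This is exactly Kasner near $|x|=x_0/\delta$. On compact subsets of $\Omega$, it is smooth in $\delta$ and equals $\delta\Phi_1+O(\delta^2)$. The next lemma controls it for large $|x|$, together with a correction to be added later.

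\begin{lemma}\label{far}
Let $\Theta$ be a $\Lambda$-periodic field which, on each side, is an affine function of $x$ plus a decaying field. On $2\le|x|\le x_0/\delta$,
$$\big|\Ric\big(G(\Phi^{\mathrm{out}}_\delta+\delta^2\chi(\delta x)\Theta)\big)\big|\le C\big(\delta^2|x|e^{-c|x|}+\delta^3\big),$$
where $C$ and $c$ also depend on $\Theta$.
\end{lemma}

\begin{proof}
Write the field as $\Phi=\Phi^\pm(\delta x)+\Xi$. Then $|\Phi|\le C\delta|x|$ and
$$|\Xi|\le C\delta,\quad|\p\Xi|\le C(\delta e^{-c|x|}+\delta^2),\quad\p^2\Xi=\delta\chi(\delta x)\,\p^2\Phi_1+O(\delta^2e^{-c|x|}+\delta^3).$$
The $i$th derivatives of $\Phi^\pm(\delta x)$ are $O(\delta^i)$, and \eqref{quasilinear} vanishes for this field. Subtracting, we get
$$\Ric(G(\Phi))=\delta\chi(\delta x)\,\mathsf P(\Phi)\,\p^2\Phi_1+O(\delta^2e^{-c|x|}+\delta^3).$$
Since $\mathsf P(0)\,\p^2\Phi_1=0$, the first term is $O(\delta^2|x|e^{-c|x|})$.
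\end{proof}

\subsection{Inserting the bubbles}

Put $\mu=\delta m$ and give $t_1,\ldots,t_N$ the period $8\pi\mu$. For each $j$, we remove the product of the ball $|X-X_j|\le s_0$ with the circle $t_j$, and replace it by $\{s\le s_0\}\subseteq B_\mu$. The other $t_l$ remain as product factors. On this region $\delta\le Cs$.

Centre the coordinates at $X_j$. For $l\ne j$, let $u_l$ be the component $U_l$ of $\Phi_1$, which is smooth and harmonic on the ball. Let $\ell_l=u_l^{(1)}$ and $\ell_\Sigma=\sum_{l\ne j}\ell_l$. Let $R$ be the rotation dual to the component $A$ of $\Phi_1$. Let $h$ be given by Lemma \ref{firstorder} for the function $v$ of \eqref{balance}. By Lemma \ref{secondorder}, there are $q$ and $\alpha$ of order $2$ with
\begin{equation}\label{qalpha}
\Ric'q=\sum_{l\ne j}d\ell_l^2+\tfrac12d\ell_\Sigma^2+T(dR^\flat),\qquad d^*d\alpha=\iota_{\nabla(2\ell_0+\ell_\Sigma)}dR^\flat.
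\end{equation}
By averaging, we choose them $D$-equivariantly. Define a smooth metric by \eqref{fourd}, with
\begin{equation}\label{inner}
\begin{aligned}
\bar g&=g_\mu+\delta h+\delta^2q,&\qquad A&=\delta R^\flat+\delta^2\alpha,\\
U_0&=\delta\hat u_0+\tfrac12\delta^2|R|^2,&U_l&=\delta\hat u_l\quad(l\ne0,j).
\end{aligned}
\end{equation}

\begin{lemma}\label{bubble}
This metric satisfies $|\Ric|\le C_1\delta^2s$, where $C_1$ is independent of $\delta$. If we add $\delta^2$ times fixed affine functions to the $U_l$ with $l\ne j$, and $\delta^2R'^\flat$ to $A$ for a fixed rotation $R'$, then $|\Ric|\le C_1\delta^2s+O(\delta^3)$.
\end{lemma}

\begin{proof}
Let $\tau=\bar g-g_\mu$, so that $|\nabla^i\tau|\le C\delta s^{2-i}$. By Lemma \ref{firstorder}(2),
$$\Ric(\bar g)=\Ric'\tau+O\big(|\tau||\nabla^2\tau|+|\nabla\tau|^2\big)=\delta^2\Ric'q+O(\delta^2s).$$
We also have $e^\Psi=1+O(\delta)$ and
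$$dU_l=\delta\,d\ell_l+O(\delta s),\qquad F=\delta\,dR^\flat+O(\delta^2s),\qquad|\nabla^2U_l|+|\nabla F|\le C\delta/s.$$
So the first equation in \eqref{qalpha} gives $\cG=O(\delta^2s)$.

Computing $\Delta U_l$ and $d^*F$ with $g_\mu$ instead of $\bar g$ changes them by $O(|\tau|\delta/s+|\nabla\tau|\delta)=O(\delta^2s)$. With respect to $g_\mu$, we have
$$\Delta U_0=\tfrac14\delta^2|dR^\flat|^2+O(\delta^3),\qquad\Delta U_l=O(\delta^3)\quad(l\ne0,j),\qquad d^*F=\delta^2d^*d\alpha.$$
Hence all the $\cE_l$ are $O(\delta^2s)$, and so is $\cM$ by the second equation in \eqref{qalpha}. Lemma \ref{reduction} gives the first assertion.

The terms added in the second assertion solve $\Delta U=0$ and $d^*dA=0$ for $g_\mu$. Their first derivatives are $O(\delta^2)$ and their second derivatives are $O(\delta^2/s)$. They therefore change $\cG$, $\cM$ and $\cE_l$ by $O(\delta^3)$.
\end{proof}

For $s>\mu$, the metric defined by \eqref{inner} is admissible, so it equals $G(\Phi_\delta^{\mathrm{in}})$ for some field. On compact subsets of the punctured ball, this field is smooth in $\delta$ up to $\delta=0$. By \eqref{schw}, \eqref{balance} and Lemma \ref{firstorder}, it equals $\delta\Phi_1+O(\delta^2)$. We join $\Phi_\delta^{\mathrm{in}}$ to $\Phi_\delta^{\mathrm{out}}$ by a fixed radial cutoff on $s_0/2\le s\le s_0$, and call the result $\Phi_\delta$.

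\begin{lemma}\label{error}
There is a $D$-invariant admissible tensor $E$ such that
$$\Ric(G(\Phi_\delta))=\delta^2E+O(\delta^3)$$
smoothly on compact subsets of $\Omega$. It extends continuously by zero to the points $X_j$, is exponentially small as $|x|\to\infty$, and satisfies $\cB E=0$ as a distribution on $\R\times\R^2/\Lambda$.
\end{lemma}

\begin{proof}
The expansion holds because $\Phi_\delta=\delta\Phi_1+O(\delta^2)$ is smooth in $\delta$ and $L\Phi_1=0$. Lemma \ref{bubble} gives $|E|\le C_1s$ near $X_j$, and Lemma \ref{far} with $\Theta=0$ gives the bound at infinity. Dividing the contracted Bianchi identity by $\delta^2$ and letting $\delta\to0$ gives $\cB E=0$ on $\Omega$. This extends across the $X_j$, since $E$ is bounded and a cutoff at radius $\e$ in $\R^3$ has gradient of $L^1$-norm $O(\e^2)$.
\end{proof}

\subsection{The second-order correction}

It remains to cancel $E$ up to a small error, by a field which can be carried across the bubbles.

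\begin{lemma}\label{correction}
For every $\e>0$ there are a smooth field $\Phi_2$ on $\R\times\R^2/\Lambda$ and a radius $0<s_1\le\min(\e,s_0/2)$ such that:
\begin{itemize}
\item[\textup{(1)}] $|L\Phi_2+E|\le2\e$;
\item[\textup{(2)}] on each side, $\Phi_2$ is an affine function of $x$ plus a decaying field;
\item[\textup{(3)}] on the ball of radius $s_1$ about $X_j$, the field $\Phi_2$ has $\gamma=0$ and $V=0$, its functions $U_l$ are affine, and its $1$-form $A$ is a rotation form.
\end{itemize}
\end{lemma}

\begin{proof}
Since $E$ is uniformly continuous, a radial mollification $E'$ of $E$ satisfies $|E'-E|\le\e$. It is smooth, decaying, admissible and $D$-invariant, and $\cB E'=0$. Let $k=\frac1{2\pi}\Gamma*E'$, componentwise. Then $\Delta k=2E'$, and $\cB k=0$ because $\cB$ has constant coefficients. Define $\Phi_2$ by $k=G'(0)\Phi_2$. By \eqref{linear}, $L\Phi_2=-E'$. Property (2) follows from the asymptotics of $\Gamma$.

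We obtain (3) in three steps. First, consider the function $V=\frac12(S+U_j)$ of $\Phi_2$. Its $w$-derivatives vanish at $X_j$, because the stabilizer of $X_j$ in $D$ acts by $-1$ on the $w$-plane. Its value and its $x$-derivative at $X_j$ are independent of $j$. So, by adding a single affine function of $x$ to each of $U_1,\ldots,U_N$, we can make the $1$-jet of $V$ vanish at $X_j$ for every $j$. This preserves (2) and does not change $L\Phi_2$.

Next, let $J$ be the affine Taylor polynomial of $\Phi_2$ at $X_j$. For small $\nu>0$, choose a function $\beta(s)\in[0,1]$ which vanishes for $s\le\nu^2$, equals $1$ for $s\ge\nu$, and satisfies $|s\beta'|+|s^2\beta''|\le C/|\log\nu|$. Near $X_j$, replace $\Phi_2$ by $J+\beta(\Phi_2-J)$. Since $\Phi_2-J$ vanishes to second order, the new field satisfies
$$L\Phi_2+E=\beta(E-E')+(1-\beta)E+O(1/|\log\nu|).$$
Since $|E|\le C_1\nu$ on $s\le\nu$, property (1) holds for small $\nu$.

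Now $\Phi_2$ is affine near $X_j$, with $V=0$. Lemma \ref{gauge} gives the rest of (3) without changing $L\Phi_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wall}]
Fix $\e>0$ and take $\Phi_2$ and $s_1$ from Lemma \ref{correction}. The implied constants below may depend on $\e$, but $C_1$ does not. Outside the balls of radius $s_1$, we use the metric
$$G\big(\Phi_\delta+\delta^2\chi(\delta x)\Phi_2\big).$$
Inside the balls of radius $s_1/2$, we modify \eqref{inner} as in the second part of Lemma \ref{bubble}, using the affine functions and the rotation in Lemma \ref{correction}(3). On $s_1/2\le s\le s_1$, the two definitions differ only in whether this rotation is dualized by $g_0$ or by $g_\mu$. They therefore agree up to $O(\delta^3)$ with all derivatives, and we join them by a cutoff.

We estimate the Ricci tensor on three regions.
\begin{itemize}
\item On $s\le s_1$, Lemma \ref{bubble} gives $|\Ric|\le C_1\e\delta^2+O(\delta^3)$.
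\item By Lemma \ref{far}, there is an $x_1$, independent of $\delta$, such that $|\Ric|\le\e\delta^2+O(\delta^3)$ on $x_1\le|x|\le x_0/\delta$.
\item What remains lies over a compact subset of $\Omega$. There $\Ric=\delta^2(E+L\Phi_2)+O(\delta^3)$, so $|\Ric|\le2\e\delta^2+O(\delta^3)$.
\end{itemize}
Taking first $\e$ and then $\delta$ small, we get $|\Ric|\le\eta\delta^2$ everywhere.

Lift the metric from $\R^2/\Lambda$ to $\R^2$, and multiply lengths and coordinates by $\delta$. This gives $W_0$. The metric is $g_{K^\pm}$ near its two boundary components, so we can attach $W_\pm$. The circles now have period $8\pi m\delta^2$. This proves (1), (2) and the statement about the action in (3).

As $\delta\to0$, the metric is $(1+o(1))$-bi-Lipschitz to a Schwarzschild metric times a flat factor on each inserted piece, and to $G(\Phi^\pm(x))$ on the rest of $W_0$. Since $X:B_\mu\to\R^3$ is $1$-Lipschitz, the gradient bound in (3) follows. Finally, every point of $W_0$ is within distance $O(\delta)$ of a line in the $x$-direction which misses the inserted pieces, and this gives (4).
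\end{proof}

\section{The limit spaces}\label{seclimit}

We now turn to Theorems \ref{main} and \ref{variants}. We cap off the inner end of a wall, choose the parameters so that the outer end has $a+b>1$, and rescale.

\subsection{The periodic Schwarzschild solution}

Fix $u>0$ and let
\begin{equation}\label{exponents}
(p_1,p_2,p_3)\coloneqq\frac{(-u,\ 1+u,\ u+u^2)}{1+u+u^2}.
\end{equation}
Then $\sum p_i=\sum p_i^2=1$ and $-\frac13\le p_1<0$. The following is the Riemannian form of the periodic black hole of Myers and Korotkin--Nicolai. See \cite{krwy24} for its interpretation as a complete manifold.

\begin{theorem}[Myers \cite{mye87}, Korotkin--Nicolai \cite{kn94}]\label{mkn}
Let $0<c<1$. There is a complete Ricci-flat $4$-manifold with an isometric action of $T^2\times\Z$ and $T^2$-invariant functions $\varrho\ge0$ and $z$ such that:
\begin{itemize}
\item[\textup{(1)}] $z$ is smooth, $\Z$ acts by integer translations of $z$, and the sublevel sets of $\varrho$ are compact modulo $\Z$;
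\item[\textup{(2)}] on $\{\varrho>0\}\cong(0,\infty)\times\R\times T^2$, the metric is
$$e^{2(k-U)}(d\varrho^2+dz^2)+e^{2U}d\phi_2^2+\varrho^2e^{-2U}d\phi_3^2;$$
\item[\textup{(3)}] as $\varrho\to\infty$, the functions $U-c\log\varrho$ and $k-c^2\log\varrho$ converge exponentially to constants, with all derivatives.\qed
\end{itemize}
\end{theorem}

Here $U$ is the renormalized sum of the Schwarzschild potentials of the rods $[i,i+c]$, $i\in\Z$, and $k$ solves $k_\varrho=\varrho(U_\varrho^2-U_z^2)$ and $k_z=2\varrho U_\varrho U_z$. Part (3) comes from Fourier expansion in $z$. Near each rod, the metric is a distorted Schwarzschild metric in the sense of Geroch--Hartle \cite{gh82}, and their equilibrium condition holds by reflection symmetry. As the rods are translates of each other, one choice of the periods of $\phi_2$ and $\phi_3$ makes the metric smooth everywhere.

\begin{lemma}\label{cap}
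For every $\eta>0$ there are $L_2,L_3\le1$ and a complete $4$-manifold $Q=Q_0\cup Q_1$ with $|\Ric|\le\eta$, where
$$Q_1=[\tfrac14,\infty)\times\R\times\R/L_2\Z\times\R/L_3\Z\quad\text{has the metric}\quad dr^2+\sum_{i=1}^3r^{2p_i}dz_i^2.$$
Every point of $Q_0$ is within distance $1$ of $Q_1$, and $z_1$ extends to $Q$ with $|dz_1|\le2$ on $Q_0$. Some translation of $z_1$ by a positive amount at most $1$ extends to an isometry of $Q$, which generates a cocompact action on $Q_0$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{mkn} with $c=1/(1+u)$. If $U$ and $k$ are replaced by their asymptotic forms, we get the stated Kasner metric. Here $r$ is a multiple of $\varrho^{1-c+c^2}$, and $z_1,z_2,z_3$ are multiples of $z,\phi_2,\phi_3$.

Multiply lengths and $r$ by a small $\nu>0$, and $z_i$ by $\nu^{1-p_i}$. This preserves the Kasner form, and makes the three periods tend to zero with $\nu$. On $\frac18\le r\le\frac14$, the metric converges smoothly to the Kasner metric as $\nu\to0$, so we can interpolate there with $|\Ric|\le\eta$.

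Outside a fixed sublevel set of $\varrho$, the metric is $2$-bi-Lipschitz to the Kasner metric, for which $|dz_1|=r^{-p_1}\le1$ on $r\le1$. On that sublevel set, $|dz_1|=O(\nu^{-p_1})$ and the distance to the complement is $O(\nu)$. This gives the remaining bounds.
\end{proof}

\subsection{A tilted wall}

Add a flat factor $\R$ with coordinate $z_4$. In the coordinates $(z_1,\ldots,z_4,t_1,\ldots,t_N)$, let
$$K^-\coloneqq\diag(p_1,p_2,p_3,0,\ldots,0).$$
Choose $0<\omega<\pi/2$ with $p_2\sin^2\omega<-p_1$, and define the coordinates of \S\ref{introwalls} by
$$w_1=z_2\cos\omega+z_4\sin\omega,\quad w_2=z_3,\quad t_0=-z_2\sin\omega+z_4\cos\omega,\quad t_{N+1}=z_1.$$
Then \eqref{sigma} holds with $\sigma=-p_1-p_2\sin^2\omega$.

Let $H=\tr K^+=1-\kappa$. The $z_1$-axis is an eigendirection of $K^+$ with eigenvalue $p_1$. The $(z_2,z_4)$-plane is also invariant, and there $K^+$ is
\begin{equation}\label{block}
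\begin{pmatrix}p_2-\kappa\cos^2\omega&-\kappa\sin\omega\cos\omega\\-\kappa\sin\omega\cos\omega&-\kappa\sin^2\omega\end{pmatrix}.
\end{equation}
The determinant is $-p_2\kappa\sin^2\omega<0$. We can therefore define $a,b,b'>0$ by requiring that $p_1=-Ha$ and that the eigenvalues of \eqref{block} be $-Hb$ and $Hb'$.

Since the off-diagonal entry is non-zero, a unit eigenvector for $-Hb$ has a non-zero $z_4$-component, whose absolute value we call $c_0$. This is the purpose of the tilt: it allows the unbounded coordinate $z_4$ to acquire the exponent $-b$.

\begin{lemma}\label{numbers}
For $3<d<2+2/\sqrt3$, one can choose $u$, $N$ and $\omega$ so that $2+a+b=d$. If $d<3+2/503$, one can take $N=23$.
\end{lemma}

\begin{proof}
Fix $u$ and $N$, and let $\nu=N/(N+1)$. The sum $a+b$ is continuous in $\omega$. At the upper end of the allowed interval, $\kappa\to0$ and $a+b\to-p_1<1$. As $\omega\to0$, we have $\kappa\to-2\nu p_1$ and $Hb\to\max(-2\nu p_1-p_2,0)$. By \eqref{exponents}, the limit of $a+b$ is then at least
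$$\frac{2u\nu-1}{1+u+u^2-2u\nu}.$$
For $u=7/5$ and $N=23$, this is $505/503$. For $u=(1+\sqrt3)/2$, it tends to $2/\sqrt3$ as $N\to\infty$. The intermediate value theorem finishes the proof.
\end{proof}

Fix such $u$, $N$ and $\omega$. Given $\eta>0$, take $Q$ from Lemma \ref{cap}. Then take $W$ from Proposition \ref{wall}, with
$$\Lambda=(L_2\cos\omega)\Z\times L_3\Z$$
and $1/\delta$ a large integer. The translations of $z_2$ by $L_2$ and of $z_3$ by $L_3$ move $w$ by elements of $\Lambda\subseteq\delta\Lambda$. They generate a free and properly discontinuous isometric action of $\Z^2$ on $W$. With $r=1+\xi$, the quotient agrees with $Q\times\R\times T^N$ on $\frac14\le r\le\frac12$. Gluing along this region gives a complete $(N+5)$-manifold $M_\eta$ with $|\Ric|\le\eta$.

The functions $z_1$ and $z_4$ are defined on all of $M_\eta$. Let $M_\eta^+=W_+/\Z^2$, and on this region put $R\coloneqq\xi+1/H$. The following hold with $C$ and $p<1$ independent of $\eta$.
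\begin{itemize}
\item[(A)] Outside $M_\eta^+$, we have $|dz_1|+|dz_4|\le C$, and the distance to $M^+_\eta$ is at most $C$.
\item[(B)] On $M_\eta^+$, the forms $dR,dz_1,dz_4$ are orthogonal, $|dR|=1$, $HR\ge1$, and
$$|dz_1|^2=(HR)^{2a},\qquad|dz_4|^2=c_0^2(HR)^{2b}+(1-c_0^2)(HR)^{-2b'}.$$
\item[(C)] The fibres of $(R,z_1,z_4):M^+_\eta\to\R^3$ are tori of diameter at most $CR^p$.
\end{itemize}
Indeed, (A) follows from Proposition \ref{wall} and Lemma \ref{cap}, and (B) is read off from $g_{K^+}$. For (C), all the periods are at most $1$. The exponents of $g_{K^+}$ are less than $1$, because their squares add up to $1$ and at least two of them are non-zero.

\subsection{Grushin half-spaces}

For $\e>0$, let $Y^\e\subseteq Y_{a,b}$ be the subset $\rho\ge\e$. The coefficients of \eqref{grushin} decrease with $\rho$, so the map $\rho\mapsto\max(\rho,\e)$ does not increase lengths. Hence the intrinsic and extrinsic distances on $Y^\e$ agree.

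\begin{lemma}\label{dimension}
The space $Y_{a,b}$ is proper and homeomorphic to $[0,\infty)\times\R^2$. Its boundary has Hausdorff dimension $2+a+b$, and the tangent cone at every boundary point is $Y_{a,b}$ itself.
\end{lemma}

\begin{proof}
A path of length $l$ starting at height $\rho_0$ stays below height $\rho_0+l$. It therefore changes $y_1$ by at most $l(\rho_0+l)^a$ and $y_2$ by at most $l(\rho_0+l)^b$. Conversely, let
$$h=\max\big(|y_1-y_1'|^{1/(1+a)},\ |y_2-y_2'|^{1/(1+b)}\big).$$
Two points above $y$ and $y'$ of height at most $h$ are joined by a path of length at most $4h$, which rises to height $h$, crosses, and descends.

These two estimates identify the completion with $[0,\infty)\times\R^2$ and show that it is proper. They also show that the distance on the boundary lies between $h$ and $4h$. A boundary ball of radius $l$ thus has Lebesgue measure comparable to $l^{2+a+b}$, which gives the dimension. The last statement follows from the translations in $y$ and the homotheties $(\rho,y_1,y_2)\mapsto(\nu\rho,\nu^{1+a}y_1,\nu^{1+b}y_2)$.
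\end{proof}

\subsection{Convergence}

Let $M_i$ be $M_\eta$ for $\eta=i^{-3}$, with all lengths divided by $i$. Then $|\Ric|\le1/i$ on $M_i$. Let $o_i$ be a point of $\p M_i^+$ with $z_1=z_4=0$.

\begin{proposition}\label{convergence}
The sequence $(M_i,o_i)$ converges to $(Y_{a,b},0)$ in the pointed Gromov--Hausdorff sense.
\end{proposition}

\begin{proof}
Put
$$\rho=\frac Ri,\qquad y_1=\frac{z_1}{i(Hi)^a},\qquad y_2=\frac{z_4}{c_0\,i(Hi)^b}.$$
By (B), the differentials of these functions are orthogonal on $M_i^+$, and
\begin{equation}\label{norms}
|d\rho|=1,\qquad|dy_1|=\rho^a,\qquad\rho^{2b}\le|dy_2|^2\le\rho^{2b}+Ci^{-2b}.
\end{equation}
By (A), $|dy_1|+|dy_2|\to0$ uniformly on the complement of $M_i^+$, and this complement lies within distance $C/i$ of $M_i^+$.

Fix $\e>0$ and define $\pi_i:M_i\to Y^\e$ by $\pi_i=(\max(\rho,\e),y_1,y_2)$, where the first component is $\e$ outside $M_i^+$. By the bounds above, $\pi_i$ is $(1+o(1))$-Lipschitz as $i\to\infty$.

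For large $i$, every point of $M_i$ is within distance $2\e$ of $\{\rho\ge\e\}$. On this set, $\pi_i$ is a torus bundle over $Y^\e$, and by \eqref{norms} the horizontal lift of a path is no longer than the path. By (C), the diameters of the fibres tend to zero uniformly over bounded sets. Hence, for $q,q'$ in a ball of fixed radius about $o_i$,
$$d(\pi_iq,\pi_iq')-o(1)\le d(q,q')\le d(\pi_iq,\pi_iq')+8\e+o(1).$$
Lifting paths also shows that each ball about $\pi_i(o_i)=(\e,0,0)$ is contained in the image of the ball about $o_i$ of radius larger by $2\e$. Since $Y^\e$ is $\e$-dense in $Y_{a,b}$ and $\e$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose the parameters by Lemma \ref{numbers}, and let $n=N+5$. By Proposition \ref{convergence}, the limit is $Y_{a,b}$ with $2+a+b=d$. Its interior is a smooth Riemannian $3$-manifold. By Lemma \ref{dimension}, its boundary has Hausdorff dimension $d>3$. The tangent cone at a boundary point also has Hausdorff dimension $d$, which is not an integer, so every boundary point is singular.
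\end{proof}

\begin{proof}[Proof of Theorem \ref{variants}]
(1) The translation of $z_1$ from Lemma \ref{cap} extends to an isometry of $M_\eta$. So does the translation of $z_4$ by $\delta L_2\cot\omega$, since it moves $w$ by an element of $\delta\Lambda$. In the coordinates $y_1,y_2$ on $M_i$, both periods tend to zero. We can therefore divide $M_i$ by multiples of these translations whose periods tend to $1$.

Choose a smooth non-decreasing function $\varphi$ with $\varphi(\rho)=\rho$ for $\rho\le1$ which is constant for $\rho\ge2$. On $\rho\ge1$ the metric is $d\rho^2+h_i(\rho)$, where $h_i(\rho)$ is a flat metric on a torus. Replace it by $d\rho^2+h_i(\varphi(\rho))$. In a suitable basis, the warping functions are constant multiples of fixed powers of $\varphi$, so the sectional curvature on $\rho\ge1$ is bounded independently of $i$. Cut along $\rho=3$ and double. The resulting manifolds are closed and have uniformly bounded diameter and Ricci curvature.

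The proof of Proposition \ref{convergence}, applied to both halves, shows that they converge to the double of $[0,3]\times\R^2/\Z^2$ with the metric $d\rho^2+\varphi^{-2a}dy_1^2+\varphi^{-2b}dy_2^2$. This space is a smooth Riemannian $3$-manifold away from the two tori $\rho=0$, near which it is locally isometric to $Y_{a,b}$. So it has rectifiable dimension $3$ and Hausdorff dimension $d$.

(2) The products $M_i^k\times\R^j$ converge to $Y_{a,b}^k\times\R^j$, which has rectifiable dimension $3k+j$. By the proof of Lemma \ref{dimension}, each of its strata is locally bi-Lipschitz to a product of lines and snowflaked lines. The largest Hausdorff dimension of a stratum is therefore $kd+j$. The difference $k(d-3)$ is unbounded in $k$. Since $7(2/\sqrt3-1)>1$, the numbers $7d+j$ cover $(21,\infty)$.
\end{proof}

\end{document}
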